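\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\renewcommand\labelenumi{(\roman{enumi})}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\g{\mathfrak g}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fh{\mathfrak h}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\fs{\mathfrak s}
\newcommand\fu{\mathfrak u}
\newcommand\fv{\mathfrak v}
\newcommand\bG{\mathbf G}
\newcommand\bH{\mathbf H}
\newcommand\F{\mathbb F}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\dd{\,\mathrm d}
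\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\codim{codim}
\DeclareMathOperator\hgt{ht}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title[Random walks in positive characteristic]{Random walks on homogeneous spaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the measure classification and equidistribution theorems of Benoist--Quint for simple groups over local fields of positive characteristic with irreducible adjoint representation.
We first show, for any linear algebraic group, that stationary measures on $G/\Lambda$ are invariant if the walk contracts no subspace of the Lie algebra.
For Zariski dense walks, we then use expansion on Grassmannians in the sense of Prohaska--Sert to show that an ergodic stationary measure lives on a finite orbit or on a closed orbit of a form of $G$ over a closed subfield.
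The same expansion rules out escape of mass for every lattice, which yields equidistribution from every starting point and a description of all orbit closures.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be a local field, $\bG$ a smooth linear algebraic group over $k$, and $\Lambda$ a discrete subgroup of $G=\bG(k)$.
A probability measure $\mu$ on $G$ moves a point $x$ of $X=G/\Lambda$ along the trajectory
\begin{align*}
x_n=g_n\dotsm g_1x,
\end{align*}
where the $g_i$ are independent with law $\mu$.
We denote by $\Gamma$ the closed subgroup generated by $\supp\mu$.
The basic problems are to list the \emph{stationary} probability measures, those with $\mu*\nu=\nu$, and to find the limit of the empirical measures $\frac1n\sum_{i<n}\delta_{x_i}$ for every $x$.
This article treats them when $k$ has positive characteristic.

\subsection{Earlier Work}
Over the reals, the model result is the following.
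\begin{theorem}[Benoist--Quint~\cite{BQ1,BQ3}]\label{thm:BQ}
Let $\Lambda$ be a lattice in a connected non-compact simple real Lie group $G$, and let $\mu$ be compactly supported with $\Ad(\Gamma)$ Zariski dense in $\Ad(G)$.
Then an ergodic stationary measure on $G/\Lambda$ is either uniform on a finite orbit or the Haar measure.
Trajectories starting on an infinite orbit almost surely equidistribute towards the Haar measure.
\end{theorem}
The papers~\cite{BQ2,BQ3} also cover $p$-adic Lie groups, and the torus had been treated in~\cite{BFLM}.
Building on Eskin--Lindenstrauss~\cite{EL} and Simmons--Weiss~\cite{SW}, Prohaska--Sert~\cite[Theorem~1.3]{PS} replaced Zariski density by a dynamical condition, \emph{uniform expansion on Grassmannians}: the walk should expand the volume of every proper subspace of the Lie algebra.
In their work this one condition excludes intermediate stationary measures and also prevents escape of mass.

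All these results belong to characteristic zero.
Benoist and Quint produce invariance under a unipotent group and then appeal to Ratner's theorem, of which we know no general analogue in positive characteristic.
What is known there concerns measures invariant under horospherical groups~\cite{Mo}, under semisimple groups in large characteristic~\cite{EG}, or under higher rank diagonal groups, with positive entropy~\cite{ELM}.
To our knowledge, the analogue of Theorem~\ref{thm:BQ} was open even for a Schottky group acting on $\PGL_2(\F_q(\!(1/t)\!))/\PGL_2(\F_q[t])$.

From now on, $k$ has characteristic $p>0$.

\subsection{Stiffness}
Let $\g$ be the Lie algebra of $G$.
For a non-zero subspace $W\subset\g$, let $\sigma(g,W)$ be the logarithm of the factor by which $\Ad(g)$ multiplies volumes on $W$.
If $\mu$ has a finite first moment, we put
\begin{align*}
\lambda(W)=\lim_{n\to\infty}\frac1n\int_G\sigma(g,W)\dd\mu^{*n}(g).
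\end{align*}
We call $\mu$ \emph{non-contracting on Grassmannians} if $\lambda(W)\ge0$ for all $W$.
We call it \emph{expanding on Grassmannians} if, in addition, $\lambda(W)>0$ for $W\ne\g$; this is the condition of~\cite{PS}, taken in expectation.
\begin{theorem}\label{thm:stiff}
If $\mu$ has a finite first moment and is non-contracting on Grassmannians, then every stationary probability measure on $X$ is $\Gamma$-invariant.
The non-contraction holds whenever the Zariski closure of $\Gamma$ is semisimple.
\end{theorem}
There is no restriction on $p$ here, and $\Lambda$ need not be a lattice.
For diffeomorphisms of real manifolds, a criterion of this kind was obtained by Brown--Eskin--Filip--Rodriguez Hertz~\cite{BEFRH} with a different method.

\subsection{Measure Classification and Equidistribution}
The remaining results assume the following.
\begin{enumerate}
\item[(H)] The group $\bG$ is connected, absolutely simple and adjoint, its adjoint representation is absolutely irreducible, and $\Gamma$ is unbounded and Zariski dense.
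\end{enumerate}
Irreducibility holds for $\PGL_n$ when $p\nmid n$.
For $p>3$ it holds in all types except $A_{n-1}$ with $p\mid n$.

Closed subfields give stationary measures that have no counterpart in Theorem~\ref{thm:BQ}.
For instance, if $k=\F_q(\!(1/t)\!)$ and $E=\F_q(\!(1/t^2)\!)$, then $\PGL_n(E)$ has a closed orbit of finite volume in $\PGL_n(k)/\PGL_n(\F_q[t])$, and it has unbounded Zariski dense subgroups.
We show that such orbits are the only new phenomenon.
For an isotropic simple $E$-group $\bH$, let $\bH(E)^+$ be the image of the $E$-points of its simply connected cover.
\begin{theorem}\label{thm:class}
Assume \textup{(H)} and that $\mu$ has a finite first moment.
Let $\Lambda$ be any discrete subgroup and $\nu$ an ergodic stationary probability measure on $X$.
Then either
\begin{enumerate}
\item $\nu$ is uniform on a finite $\Gamma$-orbit, or
\item there are a closed subfield $E\subset k$ of finite index and an $E$-form $\bH$ of $\bG$ with $\Gamma\subset\bH(E)$, such that $\nu$ is the invariant probability measure on a closed orbit of $\Gamma\,\bH(E)^+$.
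\end{enumerate}
\end{theorem}
\begin{theorem}\label{thm:equi}
Assume \textup{(H)}, that $\mu$ is compactly supported, and that $\Lambda$ is a lattice.
For every $x\in X$, the set $\overline{\Gamma x}$ is the support of a unique ergodic stationary measure, and the trajectory $(x_n)_n$ almost surely equidistributes towards this measure.
\end{theorem}
The field $E$ in Theorem~\ref{thm:class} contains $\tr\Ad(g)$ for all $g\in\Gamma$.
Taking $\mu$ uniform on a generating set, we obtain a topological statement.
\begin{corollary}\label{cor:orbits}
Let $\bG$ be as in \textup{(H)}, $\Lambda$ a lattice, and $\Delta$ a finitely generated, unbounded, Zariski dense subgroup of $G$.
Then every orbit closure $\overline{\Delta x}$ is finite or a closed orbit of finite volume of some $\Delta\,\bH(E)^+$.
If the traces of $\Ad(\Delta)$ generate a dense subfield of $k$, then $\Delta x$ is finite or dense in the open and closed set $\Delta\,\bG(k)^+x$.
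\end{corollary}
We do not treat the classification problem for reducible adjoint representations or for groups with several simple factors.

\subsection{Method}
In~\cite{PS}, expansion on Grassmannians is applied to the Lie algebra of a subgroup supplied by~\cite{EL}.
Having no such subgroup, we apply it to subspaces extracted from entropy.
The entropies of $\nu$ with respect to small compact open subgroups, averaged over scales, form a submodular function.
Such a function determines a flag in $\g$, and its growth along the walk is bounded below by the volume growth of this flag.
This inequality (Proposition~\ref{prop:main}) is used three times.
It gives invariance.
Its equality case forces the tangent measures of $\nu$ to be Haar measures.
Applied to orders of stabilizers in place of entropies, it gives recurrence.

Several ingredients have well-known origins.
Scale averages and tangent measures come from Furstenberg~\cite{Fu} and Hochman--Shmerkin~\cite{HS}.
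Submodularity was used to control dimension along real random walks by B\'enard--He~\cite{BH}; see also~\cite{BZ,Lin}.
Lemma~\ref{lem:HN} is the filtration argument of Harder--Narasimhan~\cite{HN}, and is close to the finiteness criterion for Brascamp--Lieb inequalities~\cite{BCCT}.
Invariance is derived from incompatible product structures in the spirit of Einsiedler--Katok~\cite{EK}.
The use of drift functions follows Eskin--Margulis~\cite{EM}; for one built from stabilizers, with a specially chosen walk, see~\cite{GLM}.

\subsection*{Terminology, Notation, Conventions}
We realize $\bG$ as a matrix group and put $N(g)=\max(\norm g,\norm{g^{-1}})$.
A \emph{finite first moment} means $\int\log N\dd\mu<\infty$.
We write $d=\dim\g$, and $\Lambda_x$ for the stabilizer of $x\in X$.

A \emph{box} is a compact open submodule of $\g$ over the ring of integers of $k$.
There are countably many boxes.
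We fix a box $\fb$, the norm with values in $\abs k$ and unit ball $\fb$, and an element $\varpi\in k$ with $\rho\coloneqq\abs\varpi^{-1}>1$.
These choices are arbitrary until~\S\ref{sec:class}.

Let $\ell$ be an analytic chart from a neighborhood of $1\in G$ to $\g$, with $\ell(1)=0$ and derivative the identity.
Near $1$ we have
\begin{align}\label{chart}
\begin{split}
\ell(hh')&=\ell(h)+\ell(h')+O(\norm{\ell(h)}\norm{\ell(h')}),\\
\ell(ghg^{-1})&=\Ad(g)\ell(h)+O_g(\norm{\ell(h)}^2).
\end{split}
\end{align}
Put $K_s(\fl)=\ell^{-1}(\varpi^s\fl)$ and $K_s=K_s(\fb)$.
The following hold when $s$ is large in terms of the boxes and of $g$, locally uniformly in $g$.
\begin{enumerate}
\item[(C1)] $K_s(\fl)$ is a compact open pro-$p$ subgroup. For $\fl'\subset\fl$, the map $\varpi^{-s}\ell$ induces a group isomorphism $K_s(\fl)/K_s(\fl')\cong\fl/\fl'$.
\item[(C2)] $gK_s(\fl)g^{-1}=K_s(\Ad(g)\fl)$, and conjugation by $g$ induces $\Ad(g)$ on the quotients in (C1).
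\end{enumerate}
Comparison with congruence subgroups of the matrix group gives constants $s_0$ and $C$ such that, for \emph{all} $g\in G$ and $s\ge s_0$,
\begin{align}\label{index}
[K_s:K_s\cap gK_sg^{-1}]\le CN(g)^C.
\end{align}
We enlarge $s_0$ when convenient.
For a probability measure $\nu$ on $X$, we write $\nu_x$ for the Radon measure on $G$ obtained by lifting $\nu$ along the covering $h\mapsto hx$.

\section{Expansion on Grassmannians and Stiffness}\label{sec:stiff}
We collect the facts we need about random products in~\S\ref{subsec:prelim}.
The main inequality is proved in~\S\ref{subsec:profiles}, and Theorem~\ref{thm:stiff} is deduced from it in~\S\ref{subsec:stiff}.
In this section $\mu$ has a finite first moment.

\subsection{Preliminaries on Random Products}\label{subsec:prelim}
Put $A_n=\Ad(g_n\dotsm g_1)$.
By the multiplicative ergodic theorem over local fields~\cite{Ra}, there are real numbers $\chi_1,\dots,\chi_d$ and, almost surely, a basis $v_1,\dots,v_d$ of $\g$ with
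\begin{align}\label{oseledets}
\norm[\Big]{A_n\sum_ic_iv_i}=e^{o(n)}\max_i\abs{c_i}e^{n\chi_i}
\end{align}
uniformly in the $c_i$.
Let $V_\tau$ be the span of the $v_i$ with $\chi_i\le\tau$.
Choosing a basis of $W$ adapted to this filtration, one finds
\begin{align}\label{growth}
\lambda(W)=\E\int_\R\bigl(\dim W/(W\cap V_\tau)-\mathbf 1_{\tau<0}\dim W\bigr)\dd\tau.
\end{align}

The next lemma is the compactness argument of~\cite[Proposition~2.4]{PS}.
\begin{lemma}\label{lem:uniform}
Let $G$ act continuously on a compact metrizable space $\mathcal C$, and let $\sigma\colon G\times\mathcal C\to\R$ be a continuous cocycle with $\int\max\abs{\sigma(g,\cdot)}\dd\mu(g)<\infty$.
Then some ergodic stationary measure $\zeta$ on $\mathcal C$ satisfies
\begin{align*}
\iint\sigma\dd\mu\dd\zeta\le\liminf_{n\to\infty}\frac1n\min_{c\in\mathcal C}\int\sigma(g,c)\dd\mu^{*n}(g).
\end{align*}
\end{lemma}
\begin{proof}
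Let $c_n$ attain the minimum.
Along a subsequence realizing the lower limit, $\frac1n\sum_{i<n}\mu^{*i}*\delta_{c_n}$ converges to a stationary measure.
By the cocycle identity, this measure gives equality.
Take a suitable ergodic component.
\end{proof}
\begin{proposition}\label{prop:expansion}
If the Zariski closure of $\Gamma$ is semisimple, then $\mu$ is non-contracting on Grassmannians.
Under \textup{(H)} it is expanding on Grassmannians, and there are $n_0$ and $c>0$ with
\begin{align}\label{lines}
\int\log\norm{\Ad(g)v}\dd\mu^{*n_0}(g)\ge\log\norm v+c\qquad\text{for all }v\in\g\setminus\{0\}.
\end{align}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:uniform}, it is enough to study $a=\iint\sigma\dd\mu\dd\zeta$ for an ergodic stationary measure $\zeta$ on the Grassmannian of $j$-planes.
Let $F\subset\bigwedge^j\g$ be the span of the Pl\"ucker lines of $\supp\zeta$.
It is $\Gamma$-invariant.
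By Birkhoff's theorem it is spanned by vectors of almost sure growth rate $a$, so $a$ is the top Lyapunov exponent on $F$.
A semisimple group acts on $F$ with determinant of modulus one, whence $a\ge0$.

Assume (H) and $a=0$.
The composition factors of $F$ are strongly irreducible under $\Gamma$ and have zero exponents.
Furstenberg's positivity theorem over local fields~\cite[Chapter~4]{BQbook} says that a strongly irreducible unbounded walk of determinant one has positive top exponent.
So $\Gamma$ is bounded on each composition factor.
A non-trivial representation of $\bG$ is proper on $G$, so all the factors are trivial.
Thus $\bG$ acts on $F$ unipotently, hence trivially.
The planes in $\supp\zeta$ are then $\bG$-invariant, and $j=d$.
\end{proof}

\subsection{Profiles}\label{subsec:profiles}
\begin{definition}
A \emph{profile} is a real function $\Phi$ on the set of boxes, with $\Phi(\fb)=0$, such that
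\begin{enumerate}
\item[(P1)] $\Phi(\fm)\ge\Phi(\fl)$ whenever $\fm\subset\fl$,
\item[(P2)] $\Phi(\fl\cap\fm)+\Phi(\fl+\fm)\le\Phi(\fl)+\Phi(\fm)$,
\item[(P3)] $\delta\coloneqq\Phi(\varpi\fl)-\Phi(\fl)$ does not depend on $\fl$.
\end{enumerate}
\end{definition}
By (P1) and (P3), $\abs{\Phi(\fm)-\Phi(\fl)}\le m\delta$ if $\varpi^m\fl\subset\fm\subset\varpi^{-m}\fl$.
For a subspace $V\subset\g$ and $m\ge1$, put $\fl(V,m)=(\fl\cap V)+\varpi^m\fl$.
\begin{lemma}\label{lem:slope}
The \emph{slope}
\begin{align*}
\varphi(V)=\lim_{m\to\infty}\frac{\Phi(\fl(V,m))-\Phi(\fl)}{m\log\rho}
\end{align*}
exists, equals the supremum over $m$, and does not depend on $\fl$.
It is non-increasing and lower semicontinuous in $V$, vanishes at $\g$, and satisfies
\begin{align*}
\varphi(V\cap W)+\varphi(V+W)\le\varphi(V)+\varphi(W).
\end{align*}
\end{lemma}
\begin{proof}
The boxes $\fl(V,m+n)$ and $\varpi^n\fl$ have sum $\fl(V,n)$ and intersection $\varpi^n\fl(V,m)$.
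By (P2) and (P3), the numerator is therefore superadditive in $m$.
It is at most $m\delta$, and replacing $\fl$ changes it by a bounded amount.
It is locally constant in $V$, which gives semicontinuity.
For the last inequality, apply (P2) to $\fl(V,m)$ and $\fl(W,m)$, where $\fl$ is spanned by a basis adapted to both $V$ and $W$.
\end{proof}
\begin{lemma}\label{lem:HN}
There are subspaces $0\ne W_1\subsetneq\dots\subsetneq W_r=\g$ and weights $\beta_j\ge0$ such that
\begin{align*}
\varphi(V)\ge\sum_j\beta_j\dim W_j/(W_j\cap V)
\end{align*}
for every subspace $V$, with equality for $V=0$.
\end{lemma}
\begin{proof}
The function $f=\varphi(0)-\varphi$ is non-decreasing, supermodular and upper semicontinuous.
Let $W_0=0$.
Given $W_{j-1}\neq\g$, choose $W_j\supsetneq W_{j-1}$ maximizing
\begin{align*}
\alpha_j=\frac{f(W_j)-f(W_{j-1})}{\dim W_j/W_{j-1}}.
\end{align*}
Maximality gives $\alpha_1\ge\dots\ge\alpha_r\ge0$.
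For any $V$,
\begin{align*}
f(V\cap W_j)-f(V\cap W_{j-1})&\le f((V\cap W_j)+W_{j-1})-f(W_{j-1})\\
&\le\alpha_j\dim(V\cap W_j)/(V\cap W_{j-1}).
\end{align*}
Put $\beta_j=\alpha_j-\alpha_{j+1}$, with $\alpha_{r+1}=0$.
Summation gives $f(V)\le\sum_j\beta_j\dim(V\cap W_j)$, with equality for $V=\g$.
Since $\varphi(V)=f(\g)-f(V)$, we are done.
\end{proof}
\begin{proposition}\label{prop:main}
Every profile satisfies
\begin{align*}
\liminf_{n\to\infty}\frac1n\E\,\Phi(A_n^{-1}\fb)\ge\E\int_\R\bigl(\varphi(V_\tau)-\mathbf 1_{\tau<0}\,\varphi(0)\bigr)\dd\tau\ge\sum_j\beta_j\lambda(W_j).
\end{align*}
\end{proposition}
\begin{proof}
The second inequality follows from Lemma~\ref{lem:HN} and \eqref{growth}.
For the first, fix $m$.
Let $\fm=A_n^{-1}\fb$ and $\fm_t=\fm+\varpi^t\fb$.
The boxes $\fm_{t+m}$ and $\varpi^t\fb$ have sum $\fm_t$ and intersection $\varpi^t\fl_t$, where
\begin{align*}
\fl_t=\{v\in\fb:\norm{A_nv}\le\rho^t\}+\varpi^m\fb.
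\end{align*}
Hence $\Phi(\fm_{t+m})-\Phi(\fm_t)\ge\Phi(\fl_t)$ by (P2) and (P3).
We have $\fm_t=\varpi^t\fb$ for very negative $t$, and $\fm_t=\fm$ for large $t$.
Telescoping gives
\begin{align}\label{telescope}
\Phi(A_n^{-1}\fb)\ge\sum_{t\in m\mathbb Z}\bigl(\Phi(\fl_t)-\mathbf 1_{t<0}\,m\delta\bigr).
\end{align}
The terms are bounded by $m\delta$.
They vanish unless $\abs t\log\rho\le\log N(A_n)+m\log\rho$.

Suppose that $t\log\rho/n$ tends to a number $\tau$ different from all $\chi_i$.
Then \eqref{oseledets} shows that $\fl_t=\fb(V_\tau,m)$ for large $n$.
So the right-hand side of \eqref{telescope}, divided by $n$, converges almost surely to
\begin{align*}
\int_\R\Bigl(\frac{\Phi(\fb(V_\tau,m))}{m\log\rho}-\mathbf 1_{\tau<0}\,\varphi(0)\Bigr)\dd\tau.
\end{align*}
The convergence also holds in $L^1$, because $\frac1n\log N(A_n)$ is uniformly integrable.
Finally let $m\to\infty$, using bounded convergence.
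\end{proof}

\subsection{The Profile of a Measure}\label{subsec:stiff}
Let $\nu$ be a probability measure on $X$.
For a compact open subgroup $L$, put $i_L(x)=-\log\nu(Lx)$.
If $L'\subset L$, then $i_{L'}-i_L$ is non-negative.
Its integral is the conditional entropy of the $L'$-orbit given the $L$-orbit, which is at most $\log[L:L']$.
So $i_L-i_{L'}$ is integrable for any two such subgroups.
By a diagonal argument there is a sequence $T_j\to\infty$ along which
\begin{align}\label{defPhi}
\Phi(\fl)=\lim_{j\to\infty}\frac1{T_j}\sum_{s\le T_j}\int(i_{K_s(\fl)}-i_{K_s})\dd\nu
\end{align}
exists for every box.
Here and below, finitely many initial values of $s$ are ignored.

This function is a profile.
Indeed, (P1) is clear, and (P3) follows by shifting $s$.
For (P2), note that $K_s(\fl+\fm)$ acts freely outside a set whose measure tends to zero.
On a free orbit, (C1) turns $\nu$ into a probability distribution on $(\fl+\fm)/(\fl\cap\fm)$.
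Let $I_{x,s}\ge0$ be the mutual information between the classes modulo $\fl$ and modulo $\fm$ under this distribution.
Then
\begin{align}\label{mutual}
\Phi(\fl)+\Phi(\fm)-\Phi(\fl+\fm)-\Phi(\fl\cap\fm)=\lim_{j\to\infty}\frac1{T_j}\sum_{s\le T_j}\int I_{x,s}\dd\nu(x).
\end{align}

We will use the following standard fact.
\emph{If $Y,Y'\ge0$ are finite random variables with the same law and $(Y'-Y)^-$ is integrable, then $Y'-Y$ is integrable with mean zero.}
To see it, truncate both variables at the same level and apply monotone convergence to the positive and negative parts.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:stiff}}]
Let $\nu$ be stationary.
Let $g$ and $x$ be independent with laws $\mu^{*n}$ and $\nu$, and let $h_n$ be the mutual information between $g$ and $gx$.
This is the Furstenberg entropy, and the chain rule gives $h_n=nh_1$.

The mutual information between $g$ and the orbit $K_sgx$ is the expectation of
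\begin{align*}
i_{K_s}(gx)-i_{g^{-1}K_sg}(x).
\end{align*}
This is a log-likelihood ratio, so its negative part is integrable.
By \eqref{index}, the $L^1(\nu)$-norm of $i_{g^{-1}K_sg}-i_{K_s}$ is $O(1+\log N(g))$, uniformly in $s$.
The fact above now shows that $i_{K_s}(gx)-i_{K_s}(x)$ has mean zero.
So this mutual information equals
\begin{align*}
-\iint(i_{g^{-1}K_sg}-i_{K_s})\dd\nu\dd\mu^{*n}(g).
\end{align*}
As $s\to\infty$ it increases to $h_n$.
Average over $s\le T_j$, and use (C2) and dominated convergence.
We get $nh_1=-\E\,\Phi(A_n^{-1}\fb)$.

By Proposition~\ref{prop:main}, $h_1\le-\sum_j\beta_j\lambda(W_j)\le0$.
So for $n=1$ the variables $g$ and $gx$ are independent, which means that $g_*\nu=\nu$ for $\mu$-almost every $g$.
The stabilizer of $\nu$ is closed, so it contains $\Gamma$.
The last assertion of the theorem is part of Proposition~\ref{prop:expansion}.
\end{proof}

\section{Measure Classification}\label{sec:class}
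We now assume (H) and fix an ergodic stationary measure $\nu$.
By Theorem~\ref{thm:stiff}, it is $\Gamma$-invariant, and hence $\Gamma$-ergodic.
After an algebraic preparation in~\S\ref{subsec:ring}, we identify the tangent measures of $\nu$ in~\S\ref{subsec:tangent}.
In~\S\ref{subsec:invariance} their translation invariance is converted into invariance of $\nu$, and~\S\ref{subsec:homog} completes the proof of Theorem~\ref{thm:class}.

\subsection{A Ring of Projections}\label{subsec:ring}
\begin{lemma}\label{lem:fg}
An unbounded Zariski dense subgroup $\Delta\subset G$ contains an element $\gamma$ for which $\Ad(\gamma)$ has spectral radius greater than $1$.
It also contains a finitely generated, unbounded, Zariski dense subgroup.
\end{lemma}
\begin{proof}
By Burnside's theorem, $\Ad(\Delta)$ spans $\End(\g)$.
If its traces were bounded, it would be bounded; this gives $\gamma$.
Among the finitely generated subgroups containing $\gamma$, choose one whose Zariski closure has maximal dimension.
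The identity component of this closure is non-trivial and normalized by $\Delta$, so it is $\bG$.
\end{proof}
Fix such an element $\gamma\in\Gamma$.
Write $\g=\fu\oplus\fv$, where $\fu$ belongs to the eigenvalues of $\Ad(\gamma)$ of maximal modulus and $\fv$ to the others.
Both summands are non-zero.
By Zariski density and irreducibility, there is $g_0\in\Gamma$ such that $\fu'=\Ad(g_0)\fu$ is complementary to $\fv$ and different from $\fu$.
Let $e$ and $e'$ be the projections with kernel $\fv$ onto $\fu$ and $\fu'$.
Let $R\subset\End(\g)$ be the smallest closed unital subring containing all $\Gamma$-conjugates of $e$ and $e'$.
\begin{proposition}\label{prop:ring}
The scalars in $R$ form a closed subfield $Z\subset k$ of finite index.
The ring $R$ is a central simple $Z$-algebra, and it contains $\Ad(\Gamma)$.
\end{proposition}
\begin{proof}
\emph{Step 1: $R$ spans $\End(\g)$ over $k$.}
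Its span $B$ is an algebra normalized by $\bG$.
Over $\bar k$, the radical of $B$ maps $\g$ to a proper invariant subspace, so it is zero.
The central idempotents are fixed by the connected group $\bG$, so they are trivial.
Thus $B$ is absolutely simple.
By the double centralizer theorem, it suffices to show that the centralizer $B'$ of $B$ consists of scalars.

If not, $\bG$ acts non-trivially on $B'$ by conjugation.
This representation is proper and has determinant one.
So there is a non-zero $c\in B'$ with $\Ad(\gamma)^{-n}c\Ad(\gamma)^n\to0$.
The element $c$ commutes with $e$, and conjugation by $\gamma$ on $\End(\fu)$ has only eigenvalues of modulus one.
Hence $ce=0$.
Then $c$ annihilates the ideal $BeB=B$, a contradiction.

\emph{Step 2: $Z=R\cap k$ is a field.}
By Razmyslov~\cite{Rz}, there is a multilinear non-commutative polynomial $P$ with integer coefficients that takes scalar values on $\End(\g)$ and is not identically zero there.
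By Step 1, we can fix all variables but one in $R$ so that $P$ becomes a non-zero linear form $\psi$.
It satisfies $\psi(R)\subset Z$.
The forms $y\mapsto\psi(ryr')$ with $r,r'\in R$ have no common zero other than $0$, since their common kernel is a proper ideal.
So some $k$-linear isomorphism $\End(\g)\to k^{d^2}$ maps $R$ into $Z^{d^2}$.

The non-zero operator $e'-e$ vanishes on $\fv$ and maps $\fu$ into $\fv$.
Its conjugates by $\gamma^n$ lie in $R$.
They tend to $0$ as $n\to+\infty$ and to infinity as $n\to-\infty$.
Therefore $Z$ contains elements $a,b$ with $0<\abs a<1<\abs b$.
The closed ring $Z$ is a module over $\F_p[\![a]\!]$, so it is open in its span over $\F_p(\!(a)\!)$.
That span is a closed subfield of finite index in $k$, and multiplication by powers of $b$ shows that $Z$ is all of it.
Now $\dim_ZR\le d^2$, so $R\otimes_Zk=\End(\g)$, and $R$ is central simple over $Z$.

\emph{Step 3: $\Ad(\Gamma)\subset R$.}
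This is a descent argument in the style of Vinberg~\cite{Vi}.
The automorphism group of $R$ is a $Z$-form of $\PGL(\g)$, and $\Gamma$ maps to its $Z$-points.
The Zariski closure of the image is a smooth $Z$-group which becomes, over $k$, the image of $\bG$.
The map $\g\to\mathfrak{pgl}(\g)$ is non-zero, hence injective.
So the Lie algebra of this $Z$-group is a $\Gamma$-invariant $Z$-form of the vector space $\g$.
It follows that $\tr\Ad(g)\in Z$ for all $g\in\Gamma$.

By Skolem--Noether, $\Ad(g)=c(g)r(g)$ with $c(g)\in k^\times$ and $r(g)\in R^\times$.
If $\tr\Ad(g)\ne0$, taking traces gives $c(g)\in Z$, so $\Ad(g)\in R$.
Non-vanishing of the trace is a non-empty Zariski open condition.
Hence every element of $\Gamma$ is a product of two elements of $\Gamma$ satisfying it.
\end{proof}
Let $\mathcal H$ be the set of $R$-submodules of $\g$.
It is a compact subset of the Grassmannian of $Z$-subspaces, and its elements are $\Gamma$-invariant.
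Since $ReR=R$, each $\fh\in\mathcal H$ is generated as a module by $e\fh=\fh\cap\fu$.

We now specify $\varpi$ and $\fb$.
After replacing $\gamma$ by a power, we may choose $\varpi\in Z$ such that $\rho=\abs\varpi^{-1}$ is the spectral radius of $\Ad(\gamma)$.
Put $A=\varpi\Ad(\gamma)\in R$.
Its eigenvalues on $\fu$ have modulus one, and $A^n\to0$ on $\fv$.
Choose $\fb=\fb_\fu\oplus\fb_\fv$ with $A\fb_\fu=\fb_\fu$ and $A\fb_\fv\subset\fb_\fv$.
For $s\ge s_0$, $n\ge0$ and $h\in K_{s+n}$, we then have
\begin{align}\label{zoom}
\gamma^nh\gamma^{-n}\in K_s,\qquad\varpi^{-s}\ell(\gamma^nh\gamma^{-n})=A^n\varpi^{-s-n}\ell(h)+O(\rho^{-s}),
\end{align}
with an implied constant independent of $s$, $n$ and $h$.
For $n=1$ this is \eqref{chart}.
The general case follows by induction, from $\norm A\le1$ and the ultrametric inequality.

\subsection{Tangent Measures}\label{subsec:tangent}
Let $\Phi$ be the profile \eqref{defPhi} of $\nu$, and let $\varphi$ be its slope.
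For $g\in\Gamma$ we have $i_{gLg^{-1}}=i_L\circ g^{-1}$, so $i_{gLg^{-1}}-i_L$ has mean zero.
Hence $\Phi$ and $\varphi$ are $\Gamma$-invariant.
\begin{lemma}\label{lem:equality}
If $(V,W)$ is a $\Gamma$-translate of $(\fu,\fv)$ or of $(\fu',\fv)$, then
\begin{align*}
\varphi(V)+\varphi(W)=\varphi(0).
\end{align*}
\end{lemma}
\begin{proof}
By invariance, the left-hand side in Proposition~\ref{prop:main} is zero.
Expansion on Grassmannians then forces $\beta_j=0$ for $j<r$.
Writing $\alpha=\beta_r$, we get $\varphi(V)\ge\alpha\codim V$ for all $V$, and $\varphi(0)=\alpha d$.

Now apply Proposition~\ref{prop:main} with the Dirac mass at $\gamma^{\pm1}$ in place of $\mu$:
\begin{align*}
0\ge\int_\R\bigl(\varphi(V_\tau)-\mathbf 1_{\tau<0}\,\varphi(0)\bigr)\dd\tau\ge\pm\alpha\log\abs{\det\Ad(\gamma)}=0.
\end{align*}
So $\varphi(V_\tau)=\alpha\codim V_\tau$ for all $\tau$.
The filtration for $\gamma$ contains $\fv$, and the one for $\gamma^{-1}$ contains $\fu$.
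The claim follows from the invariance of $\varphi$.
\end{proof}
For $x\in\supp\nu$, let $\theta_{x,s}$ be the image of $\nu_x|_{K_{s_0}}$ under $\varpi^{-s}\ell$, normalized so that $\theta_{x,s}(\fb)=1$.
We give the Radon measures on $\g$ the vague topology.

For $L'\subset L$, the set of $x$ with $\nu(L'x)<\varepsilon\nu(Lx)$ has measure at most $\varepsilon[L:L']$.
Hence the laws of $\theta_{x,s}$, where $x$ has law $\nu$ and $s$ is uniform in $[s_0,T_j]$, form a tight sequence.
Passing to a subsequence of $(T_j)_j$, we assume that they converge to a law $Q$.
The same estimate shows that $0\in\supp\theta$ for $Q$-almost every $\theta$.

For $\fh\in\mathcal H$, let $m_\fh$ be the Haar measure on $\fh$ with $m_\fh(\fb)=1$.
The map $\fh\mapsto m_\fh$ is a homeomorphism onto its image.
\begin{proposition}\label{prop:haar}
$Q$-almost every $\theta$ equals $m_\fh$ for some $\fh\in\mathcal H$.
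\end{proposition}
\begin{proof}
Let $(V,W)$ be as in Lemma~\ref{lem:equality}, and let $\fl=(\fl\cap V)\oplus(\fl\cap W)$ be a box containing $\fb$.
The boxes $\fl(V,m)$ and $\fl(W,m)$ have sum $\fl$ and intersection $\varpi^m\fl$.
For this pair, Lemma~\ref{lem:slope} bounds the left-hand side of \eqref{mutual} by
\begin{align*}
m\log\rho\,\bigl(\varphi(V)+\varphi(W)-\varphi(0)\bigr)=0.
\end{align*}
The right-hand side is the $Q$-average of the mutual information between the two coordinates of $\theta|_\fl$ modulo $\varpi^m\fl$.
Letting $m$ and $\fl$ grow, we conclude that almost surely $\theta$ is a product measure on $V\oplus W$.
We fix $\theta$ for which this holds for all translates of the two pairs by a countable dense subgroup of $\Gamma$.

Let $\fh$ be the group of translations preserving $\theta$.
Let $D$ be the closed subgroup generated by $\supp\theta$.
Translations have order $p$, so a translation that multiplies a non-zero measure by a constant preserves it.
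It follows that a product decomposition of $\theta$ induces direct sum decompositions of both $\fh$ and $D$.
These two closed subgroups are therefore preserved by the generators of $R$, and so they are $R$-modules.

Write $\theta=\theta_\fu\times\theta_\fv$.
The subspace $\fu'$ is the graph of $(e'-e)|_\fu\colon\fu\to\fv$.
By the product structure on $\fu'\oplus\fv$, the conditional measure of $\theta$ on $v+\fv$ is proportional to the translate by $(e'-e)v$ of a fixed measure on $\fv$, for $\theta_\fu$-almost every $v$.
It is also proportional to $\theta_\fv$.
Thus $(e'-e)(v_1-v_2)\in\fh$ for almost all $v_1,v_2$, and hence for all $v_1,v_2\in\supp\theta_\fu$.
Since $0\in\supp\theta$, we obtain $(e'-e)D\subset\fh$.

The set $\{r\in R:rD\subset\fh\}$ is thus a non-zero two-sided ideal.
As $R$ is simple, $D\subset\fh$.
So $\theta$ is carried by $\fh$ and invariant under it.
\end{proof}

\subsection{Extra Invariance}\label{subsec:invariance}
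So far, the module $\fh$ may vary with the point and with the scale.
The element $\gamma$ trades one of these dependences for the other, and this lets us remove both.
\begin{proposition}\label{prop:constant}
The law $Q$ is concentrated on a single measure $m_\fh$.
\end{proposition}
\begin{proof}
For families indexed by $(x,s)$, we write $\approx$ if their distance tends to zero in probability as $j\to\infty$, with $(x,s)$ distributed as above.
By Proposition~\ref{prop:haar}, we can choose $\fh_{x,s}\in\mathcal H$ measurably with $\theta_{x,s}\approx m_{\fh_{x,s}}$.
Every element of $\mathcal H$ is invariant under $\varpi$ and under $\Gamma$.
Using (C2) and the invariance of $\nu$, we get
\begin{align}\label{slow}
\fh_{x,s+1}\approx\fh_{x,s}\approx\fh_{gx,s}\qquad\text{for each }g\in\Gamma.
\end{align}

Fix $m$, and let $[\fh]$ denote the image of $\fh\cap\fb_\fu$ in $\fb/\varpi^m\fb$.
This is a locally constant function on $\mathcal H$.
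Choose $s_1$ so large that (C1) gives a homomorphism $K_{s_1}\to\fb/\varpi^m\fb$ and that the error in \eqref{zoom} for $s=s_1$ lies in $\varpi^m\fb$.
The groups
\begin{align*}
L_n=\gamma^nK_{s_1+n}\gamma^{-n}\subset K_{s_1}
\end{align*}
decrease with $n$.
Let $\pi_n(y)$ be the image in $\fb/\varpi^m\fb$ of the normalized restriction of $\nu_y$ to $L_n$.
Fix $y_0$ and write $y=hy_0$ with $h\in K_{s_1}$.
The values of $\pi_n(y)$ are then conditional probabilities, under $\nu_{y_0}$, of cosets of $K_{s_1+m}$ given the coset $L_nh$.
By the martingale theorem, $\pi_n(y)$ converges for $\nu$-almost every $y$, say to $\pi(y)$.

By \eqref{zoom} and $\gamma$-invariance, $\pi_n(\gamma^nx)$ is the image of $\theta_{x,s_1+n}|_\fb$ under $A^n$, taken modulo $\varpi^m\fb$.
For large $n$, the same operation sends $m_\fh$ to the uniform measure on $[\fh]$.
With $s=s_1+n$, this shows that
\begin{align*}
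\pi(\gamma^nx)\approx\text{the uniform measure on }[\fh_{x,s}].
\end{align*}
The law of the left-hand side does not depend on $n$.
Therefore $\pi(y)$ is almost surely uniform on a subgroup $w(y)$, and $w(\gamma^nx)\approx[\fh_{x,s}]$.

The first relation in \eqref{slow} now gives $w\circ\gamma=w$ almost everywhere.
Hence $w(x)\approx[\fh_{x,s}]$, and the second relation gives $w\circ g=w$ for each $g\in\Gamma$.
By ergodicity, $w$ is constant.
Since $m$ was arbitrary and $\fh\cap\fb_\fu$ determines $\fh$, the proposition follows.
\end{proof}
Let $S\subset G$ be the stabilizer of $\nu$.
It is closed and contains $\Gamma$.
\begin{lemma}\label{lem:elements}
For $v\in\fh\cap\fb_\fu$ and $s\ge s_0$, there is $u\in S\cap K_s$ with $\varpi^{-s}\ell(u)=v+O(\rho^{-s})$.
\end{lemma}
\begin{proof}
Put $h_n=\ell^{-1}(\varpi^{s+n}A^{-n}v)$ and $u_n=\gamma^nh_n\gamma^{-n}$, and note that $A^{-n}v\in\fh\cap\fb$.
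Fix $m$.
Consider the total variation distance between $(h_n)_*\nu$ and $\nu$ on the partition into $K_{s+n+m}$-orbits.
Up to the measure of the non-free $K_{s+n}$-orbits, it is the $\nu$-average of the distance between $\theta_{x,s+n}|_\fb$ and its translate by $A^{-n}v$, modulo $\varpi^m\fb$.
By Proposition~\ref{prop:constant}, it tends to zero along a subsequence.

Since $\gamma$ preserves $\nu$ and $\gamma^nK_{s+n+m}\gamma^{-n}\subset K_{s+m}$, the same holds for $(u_n)_*\nu$ and $\nu$ on the partition into $K_{s+m}$-orbits.
Take a diagonal subsequence over $m$ along which $u_n$ converges in $K_s$.
The limit preserves $\nu$, and \eqref{zoom} gives the estimate.
\end{proof}
\begin{proposition}\label{prop:stabilizer}
Either $S$ is discrete, or it is an open subgroup of finite index in $\bH(E)$ containing $\bH(E)^+$, where $\bH$ is a form of $\bG$ over a closed subfield $E$ of finite index.
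In both cases, the Lie algebra $\fs$ of $S$ belongs to $\mathcal H$ and contains $\fh$.
\end{proposition}
\begin{proof}
Suppose $S$ is not discrete, and let $K=S\cap K_{s_0}$.
The group $\Gamma$ commensurates $K$, so it normalizes the identity component of the Zariski closure of $K$.
Hence $K$ is Zariski dense.

Pink's theorem~\cite[Theorem~0.2]{Pi} applies to such compact subgroups.
It provides a closed subfield $E$ of finite index, an absolutely simple adjoint $E$-group $\bH$, and an isogeny $\bH_k\to\bG$ with non-zero derivative.
The group $K$ lies in the image of $\bH(E)$, and its closed commutator subgroup is the image of an open subgroup of $\widetilde\bH(E)$, where $\widetilde\bH$ is the simply connected cover.
As $\g$ is irreducible, the derivative is onto, so the isogeny is an isomorphism.
For the same reason, $\widetilde\bH\to\bH$ is separable.
So $K$ is open in $\bH(E)$, and $\bH(E)^+$ is open of finite index in $\bH(E)$~\cite[\S6]{BT}.

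The group $S$ preserves its own tangent space $\fs=\operatorname{Lie}\bH(E)$.
Since $\bH$ is adjoint, this gives $S\subset\bH(E)$.
An unbounded open subgroup of $\bH(E)$ contains $\bH(E)^+$, by the theorem of Tits and Prasad~\cite{Pr}.

The decomposition of $\Ad(\gamma)$ according to the moduli of its eigenvalues is defined over the complete field $E$.
Hence $e$, $e'$ and their $\Gamma$-conjugates preserve $\fs$, so $\fs\in\mathcal H$.
This also holds in the discrete case, where $\fs=0$.
In particular $\varpi\fs=\fs$.
Letting $s\to\infty$ in Lemma~\ref{lem:elements}, we get $\fh\cap\fb_\fu\subset\fs$, and therefore $\fh\subset\fs$.
\end{proof}

\subsection{Homogeneity}\label{subsec:homog}
It remains to show that $\nu$ does not spread across the $S$-orbits.
The Lie algebra $\fs$ has a $\Gamma$-invariant complement $\fc$.
Indeed, either $\fs=0$, or $\g=\fs\otimes_Ek$ and we choose an $E$-linear complement to $E$ in $k$.
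The map $z\mapsto S\ell^{-1}(z)$ is an analytic chart on $S\backslash G$ near the base point, and we identify points with their coordinates in $\fc$.
For $g\in\Gamma$, right multiplication by $g^{-1}$ fixes the base point and has derivative $\Ad(g)|_\fc$.
By the ultrametric inequality,
\begin{align}\label{transverse}
\norm{zg^{-1}}=\norm{\Ad(g)z}
\end{align}
for all small $z$, uniformly for $g$ in a compact subset of $\Gamma$.

Let $m_S$ be a Haar measure on the unimodular group $S$.
Define the \emph{height} of $x\in X$ by
\begin{align*}
\hgt(x)=\log\abs{\Lambda_x\cap K_{s_0}}.
\end{align*}
By \eqref{index}, $\abs{\hgt(gx)-\hgt(x)}=O(1+\log N(g))$.
\begin{lemma}\label{lem:transverse}
Suppose $\nu(Sx)=0$ for all $x$.
Then there is $c>0$ such that, for $\nu$-almost every $x$ and all large $s$,
\begin{align*}
\nu(K_sx)\le e^{-cs}\,m_S(S\cap K_s).
\end{align*}
\end{lemma}
\begin{proof}
The measure $\nu_x$ is left $S$-invariant.
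So it descends to a Radon measure $\bar\nu_x$ on $S\backslash G$, with
\begin{align*}
\nu_x(K_s)=m_S(S\cap K_s)\,\bar\nu_x(S\backslash SK_s).
\end{align*}
By assumption, $\bar\nu_x$ has no atom at the base point.
Moreover, $\bar\nu_{gx}$ is the image of $\bar\nu_x$ under $z\mapsto zg^{-1}$.
It suffices to prove that $\bar\nu_x(\norm z\le r)$ decays like a power of $r$.

By Lemma~\ref{lem:fg} and \eqref{lines}, there is a symmetric, finitely supported probability measure $\eta$ on $\Gamma$ that increases $\log\norm v$ on average by a definite amount.
For small $a>0$ there is then $\vartheta<1$ with
\begin{align*}
\int\norm{\Ad(g)v}^{-a}\dd\eta(g)\le\vartheta\norm v^{-a}\qquad\text{for all }v\ne0.
\end{align*}
Let $M$ bound $\norm{\Ad(g)}$ on $\supp\eta$.
Let $\mathcal O=\{\norm z\le r_0\}$ be a ball inside $S\backslash SK_{s_0}$ on which \eqref{transverse} holds for $g\in\supp\eta$.
Then $\bar\nu_x(\mathcal O)\le Ce^{\hgt(x)}$.

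Run the $\eta$-walk, with $z_i=z_{i-1}g_i^{-1}$, and let $x$ be independent of it with law $\nu$.
For $z_0\ne0$, the probability that $z_0,\dots,z_n$ all lie in $\mathcal O$ is at most $\vartheta^n(r_0/\norm{z_0})^a$.
Put
\begin{align*}
B_n=\{z_0:z_0,\dots,z_n\in\mathcal O,\ \norm{z_n}>r_0/M\}.
\end{align*}
The image of $B_n$ under $z_0\mapsto z_n$ consists of the points of $\mathcal O$ of norm greater than $r_0/M$ whose \emph{backward} trajectory stays in $\mathcal O$ for $n$ steps.
By symmetry of $\eta$, a given point lies in this image with probability at most $M^a\vartheta^n$.
Since $\nu$ is invariant, $x_n$ is independent of $g_1,\dots,g_n$.
Therefore
\begin{align*}
\E\bigl[e^{-\hgt(x_n)}\bar\nu_x(B_n)\bigr]\le CM^a\vartheta^n.
\end{align*}
The ratio $\hgt(x_n)/n$ converges almost surely, by Birkhoff's theorem applied to the bounded increments.
Its limit is zero, because every $x_n$ has law $\nu$.
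By Borel--Cantelli, almost surely $\bar\nu_x(B_n)\le\vartheta^{n/3}$ for large $n$.

Almost surely, $\bar\nu_x$-almost every point of $\mathcal O$ eventually leaves $\mathcal O$.
If its norm is at most $r_0M^{-n}$, it then belongs to some $B_i$ with $i\ge n$.
Thus $\bar\nu_x(\norm z\le r_0M^{-n})=O(\vartheta^{n/3})$.
\end{proof}
\begin{proof}[Proof of Theorem~\textup{\ref{thm:class}}]
Put $\kappa=\log[\fs\cap\fb:\fs\cap\varpi\fb]$, so that $m_S(S\cap K_s)\asymp e^{-\kappa s}$.
By \eqref{defPhi} and Propositions~\ref{prop:constant} and~\ref{prop:stabilizer},
\begin{align*}
\lim_{j\to\infty}\frac1{T_j}\int(i_{K_{T_j}}-i_{K_{s_0}})\dd\nu=\Phi(\varpi\fb)=\log[\fh\cap\fb:\fh\cap\varpi\fb]\le\kappa.
\end{align*}
If all $S$-orbits were null, Lemma~\ref{lem:transverse} and Fatou's lemma would make this limit at least $\kappa+c$.
So some orbit $Y=Sy$ has positive measure, and hence full measure by ergodicity.

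On a compact subset of $X$ the height is bounded, so the $(S\cap K_{s_0})$-orbits in $Y$ that meet it have measure bounded below.
There are only finitely many of them, so $Y$ is closed and embedded.
If $S$ is discrete, then $\nu$ is atomic and we are in case (i).
Otherwise, $Y$ is a finite union of orbits of $\Gamma\,\bH(E)^+$, each of positive measure.
By ergodicity there is only one, and we are in case (ii).
\end{proof}

\section{Equidistribution}\label{sec:equi}
In this section we assume (H), that $\mu$ is compactly supported, and that $\Lambda$ is a lattice.
We show that trajectories lose no mass at infinity (\S\ref{subsec:escape}) or on closed orbits not containing them (\S\ref{subsec:avoid}).
Theorem~\ref{thm:equi} then follows in~\S\ref{subsec:end}.

\subsection{Non-Escape of Mass}\label{subsec:escape}
The Haar measure of $K_{s_0}x$ is proportional to $e^{-\hgt(x)}$.
Since the total volume is finite, the height is a proper function on $X$.
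\begin{proposition}\label{prop:escape}
There is $C$ such that, for every $x\in X$, almost surely
\begin{align*}
\limsup_{n\to\infty}\frac1n\sum_{i<n}\hgt(x_i)\le C.
\end{align*}
In particular, all limits of the empirical measures are probability measures.
\end{proposition}
\begin{proof}
Let $\mathcal C$ be the set of profiles with $\delta=1$ whose slope vanishes on some proper subspace.
The condition $\varphi(V)=0$ means that $\Phi(\fb(V,m))=0$ for all $m$.
So $\mathcal C$ is compact for pointwise convergence.
The formulas
\begin{align*}
\sigma(g,\Phi)=\Phi(\Ad(g)^{-1}\fb),\qquad(g\Phi)(\fl)=\Phi(\Ad(g)^{-1}\fl)-\sigma(g,\Phi)
\end{align*}
define a continuous action on $\mathcal C$ and a continuous cocycle.

For $\Phi\in\mathcal C$, some $\beta_j$ with $j<r$ in Lemma~\ref{lem:HN} is positive, since otherwise $\varphi$ would be positive on all proper subspaces.
Expansion on Grassmannians and Proposition~\ref{prop:main} give $\liminf\frac1n\int\sigma(g,\Phi)\dd\mu^{*n}>0$.
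By Fatou's lemma, $\iint\sigma\dd\mu\dd\zeta>0$ for every stationary $\zeta$ on $\mathcal C$.
Lemma~\ref{lem:uniform} now provides $n_0$ and $c>0$ with
\begin{align}\label{uniformC}
\int\Phi(\Ad(g)^{-1}\fb)\dd\mu^{*n_0}(g)\ge2c\qquad\text{for all }\Phi\in\mathcal C.
\end{align}

Define
\begin{align*}
u(x)=\sum_{s\ge s_0}\log\abs{\Lambda_x\cap K_s},\qquad\Phi_x(\fl)=\sum_s\log\frac{\abs{\Lambda_x\cap K_s}}{\abs{\Lambda_x\cap K_s(\fl)}}.
\end{align*}
The second sum starts at any threshold, depending on $\fl$, beyond which (C1) applies.
Both sums have finitely many non-zero terms.
Finite subgroups satisfy $\abs{F_1}\abs{F_2}\le\abs{F_1\cap F_2}\abs{\langle F_1,F_2\rangle}$.
So $\Phi_x$ satisfies (P1), (P2) and (P3) with $\delta=\hgt(x)$, up to errors that depend on the boxes but not on $x$.
Also, by (C2),
\begin{align}\label{udiff}
u(x)-u(gx)=\Phi_x(\Ad(g)^{-1}\fb)+O(1)\qquad\text{for }g\in\supp\mu^{*n_0}.
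\end{align}

We claim that every limit of $\Phi_x/\hgt(x)$, as $\hgt(x)\to\infty$, lies in $\mathcal C$.
Such a limit is a profile with $\delta=1$.
The finite $p$-group $\Lambda_x\cap K_{s_0}$ fixes a unit vector $v_x\in\g$, and we may assume $v_x\to v$.
The centralizer $V$ of $v$ in $\g$ is proper, because $\g$ has trivial center.
For $h\in\Lambda_x\cap K_s$ we have $[\varpi^{-s}\ell(h),v_x]=O(\rho^{-s})$.
Given $m$, it follows that
\begin{align*}
\Lambda_x\cap K_s=\Lambda_x\cap K_s(\fb(V,m))
\end{align*}
once $s$ is large and $v_x$ is close to $v$.
So $\Phi_x(\fb(V,m))$ stays bounded, and the limit has $\varphi(V)=0$.
This proves the claim.

Combining the claim with \eqref{uniformC} and \eqref{udiff}, we obtain, for all $x$ and all $g\in\supp\mu^{*n_0}$,
\begin{align*}
\int u(g'x)\dd\mu^{*n_0}(g')\le u(x)-c\hgt(x)+C,\qquad\abs{u(gx)-u(x)}\le C(\hgt(x)+1).
\end{align*}
Put $H_i=\hgt(x_{in_0})+1$ and $J_n=\sum_{i\le n}H_i$.
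Let $M_i$ be the increment $u(x_{(i+1)n_0})-u(x_{in_0})$ minus its conditional expectation, so that $\abs{M_i}\le2CH_i$.
Since $H_i$ has bounded increments, $H_i^2\le C_xJ_i$ for a deterministic constant $C_x$.
Hence
\begin{align*}
\sum_i\frac{H_i^2}{J_i^2}\le\sqrt{C_x}\sum_i\frac{H_i}{J_i^{3/2}}\le3\sqrt{C_x}.
\end{align*}
So the martingale $\sum M_i/J_i$ converges almost surely, and $\sum_{i\le n}M_i=o(J_n)$ by Kronecker's lemma.
Since $u\ge0$, summation gives $cJ_n\le(C+c)(n+1)+u(x)+o(J_n)$.
The intermediate times change the height by a bounded amount, so the proposition follows.
\end{proof}

\subsection{Closed Orbits}\label{subsec:avoid}
\begin{lemma}\label{lem:avoid}
Let $Y$ be the support of an ergodic stationary measure, and let $x\notin Y$.
Then almost surely every limit $\xi$ of the empirical measures of $(x_n)_n$ satisfies $\xi(Y)=0$.
\end{lemma}
\begin{proof}
By~\S\ref{subsec:homog}, $Y$ is a closed embedded orbit of the stabilizer $S$ of the measure.
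Take $n_0$ and $c$ from \eqref{lines}, and $r_0$ so that \eqref{transverse} holds for $\norm z\le r_0$ and $g\in\supp\mu^{*n_0}$.
For $y\in X$, let $r(y)$ be the least norm of a coset $z=Sh$ with $\norm z\le r_0$ and $hy\in Y$.
Put $r(y)=r_0$ if there is no such coset.
The sublevel sets of $r$ are closed, and $r$ vanishes exactly on $Y$.

The map $z\mapsto zg^{-1}$ carries the cosets for $y$ to those for $gy$.
So $\abs{\log r(gy)-\log r(y)}\le C$ off $Y$, for $g\in\supp\mu^{*n_0}$.
Each point of $Y$ has a neighborhood in which there is exactly one coset of norm below some fixed threshold, and its norm tends to zero on approach to that point.
By \eqref{transverse} and \eqref{lines}, there is therefore an open set $O\supset Y$ with
\begin{align*}
\int\log r(gy)\dd\mu^{*n_0}(g)\ge\log r(y)+c\qquad\text{for }y\in O\setminus Y.
\end{align*}

For a large integer $b$, put $f=\max(-\log r,b)$ and $\psi(y)=\int f(gy)\dd\mu^{*n_0}(g)-f(y)$.
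Then $\psi\le C$ on $X\setminus Y$, and $\psi=0$ outside the closed set $F_b=\{-\log r\ge b-C\}$.
Moreover, $\psi\le-c$ on $O_b\setminus Y$ for some open set $O_b\supset Y$.

The trajectory never enters $Y$, and $f$ is bounded below with bounded increments.
Apply the martingale law of large numbers in each residue class modulo $n_0$.
Almost surely, $\liminf\frac1n\sum_{i<n}\psi(x_i)\ge0$.
The function $-c\mathbf 1_{O_b}+C\mathbf 1_{F_b\setminus O_b}$ is upper semicontinuous and dominates $\psi$.
Together with Proposition~\ref{prop:escape}, this gives
\begin{align*}
c\,\xi(Y)\le C\,\xi(F_b\setminus Y).
\end{align*}
The right-hand side tends to zero as $b\to\infty$.
\end{proof}
\begin{lemma}\label{lem:countable}
There are only countably many ergodic stationary measures, and each is determined by its support.
\end{lemma}
\begin{proof}
Let $\Gamma_0\subset\Gamma$ be finitely generated and Zariski dense.
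A point $g\Lambda$ on a finite orbit is fixed by one of the countably many finite-index subgroups $\Gamma_1$ of $\Gamma_0$.
Conjugation by $g^{-1}$ then gives a homomorphism $\Gamma_1\to\Lambda$.
There are countably many of these, and each determines $g$, since $\Gamma_1$ has trivial centralizer.

For the other measures, $E$ contains the local field $k_0$ topologically generated by the traces of $\Ad(\Gamma)$.
A finite extension of local fields is simple~\cite[Chapter~III, \S6]{Se}, so there are finitely many possibilities for $E$.
Next, \emph{a Zariski dense subgroup $\Delta$ preserves at most one $E$-form of the Lie algebra $\g$.}
Indeed, if it preserves $\fs$, then $\Ad(\Delta)$ spans $\End_E(\fs)$ by Burnside's theorem.
Any other invariant form is then $c\fs$ for some $c\in k^\times$.
From $[c\fs,c\fs]=c^2\fs$ we get $c\in E$.
In particular, $\Gamma$ and $E$ determine $\fs$ and $\bH(E)$.

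Let $g\Lambda$ lie on an orbit of $\bH(E)$ of finite volume.
The lattice $\Lambda\cap g^{-1}\bH(E)g$ is unbounded, and it is Zariski dense by the Borel--Wang density theorem~\cite[Chapter~II, \S4]{Ma}.
By Lemma~\ref{lem:fg}, it contains a finitely generated Zariski dense subgroup $\Delta$.
There are countably many such subgroups of $\Lambda$.
Each determines $\Ad(g)^{-1}\fs$, and hence the coset $\bH(E)g$.
So there are countably many such orbits, and each carries finitely many of our measures.

Finally, suppose two ergodic measures have the same support.
Their stabilizers then agree near the identity, so the measures are locally proportional.
Distinct ergodic measures are mutually singular, so the two coincide.
\end{proof}

\subsection{The Equidistribution Result}\label{subsec:end}
\begin{proof}[Proof of Theorem~\textup{\ref{thm:equi}}]
Almost surely, every limit $\xi$ of the empirical measures is a probability measure, by Proposition~\ref{prop:escape}.
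It is stationary, by Breiman's law of large numbers~\cite[Corollary~3.3]{BQ3}.
By Lemma~\ref{lem:countable}, $\xi$ is a countable convex combination of ergodic stationary measures.
By Lemma~\ref{lem:avoid}, each measure $\nu$ occurring with positive weight has $x\in\supp\nu$.
Since $\supp\nu$ is closed and $\Gamma$-invariant,
\begin{align*}
\overline{\Gamma x}\subset\supp\nu\subset\supp\xi\subset\overline{\Gamma x}.
\end{align*}
By Lemma~\ref{lem:countable}, there is only one such $\nu$, and hence only one limit.
\end{proof}
\begin{proof}[Proof of Corollary~\textup{\ref{cor:orbits}}]
Let $\mu$ be uniform on a finite generating set of $\Delta$, so that $\Gamma=\overline\Delta$.
Since $\bH(E)^+$ is open in $\bH(E)$, we have $\Gamma\,\bH(E)^+=\Delta\,\bH(E)^+$.
Now combine Theorems~\ref{thm:class} and~\ref{thm:equi}.
If the traces generate a dense subfield, then $E=k$ and $\bH=\bG$.
\end{proof}

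\begin{thebibliography}{99}
\bibitem{BH} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.
\bibitem{BZ} T.~B\'enard and Z.~Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.
\bibitem{BCCT} J.~Bennett, A.~Carbery, M.~Christ and T.~Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. 17 (2008).
\bibitem{BQ1} Y.~Benoist and J.-F.~Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem{BQ2} Y.~Benoist and J.-F.~Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (II)}, J. Amer. Math. Soc. 26 (2013).
\bibitem{BQ3} Y.~Benoist and J.-F.~Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (III)}, Ann. of Math. 178 (2013).
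\bibitem{BQbook} Y.~Benoist and J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.
\bibitem{BT} A.~Borel and J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. 97 (1973).
\bibitem{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
\bibitem{BEFRH} A.~Brown, A.~Eskin, S.~Filip and F.~Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.
\bibitem{EG} M.~Einsiedler and A.~Ghosh, \emph{Rigidity of measures invariant under semisimple groups in positive characteristic}, Proc. Lond. Math. Soc. 100 (2010).
\bibitem{EK} M.~Einsiedler and A.~Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
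\bibitem{ELM} M.~Einsiedler, E.~Lindenstrauss and A.~Mohammadi, \emph{Diagonal actions in positive characteristic}, Duke Math. J. 169 (2020).
\bibitem{EL} A.~Eskin and E.~Lindenstrauss, \emph{Random walks on locally homogeneous spaces}, preprint.
\bibitem{EM} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.
\bibitem{Fu} H.~Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{GLM} T.~Gelander, A.~Levit and G.~Margulis, \emph{Effective discreteness radius of stabilizers for stationary actions}, Michigan Math. J. 72 (2022).
\bibitem{HN} G.~Harder and M.~S.~Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. 212 (1975).
\bibitem{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
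\bibitem{Lin} Z.~Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.
\bibitem{Ma} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Mo} A.~Mohammadi, \emph{Measures invariant under horospherical subgroups in positive characteristic}, J. Mod. Dyn. 5 (2011).
\bibitem{Pi} R.~Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra 206 (1998).
\bibitem{Pr} G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).
\bibitem{PS} R.~Prohaska and C.~Sert, \emph{Markov random walks on homogeneous spaces and Diophantine approximation on fractals}, arXiv:1907.08090.
\bibitem{Ra} M.~S.~Raghunathan, \emph{A proof of Oseledec's multiplicative ergodic theorem}, Israel J. Math. 32 (1979).
\bibitem{Rz} Yu.~P.~Razmyslov, \emph{On a problem of Kaplansky}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).
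\bibitem{Se} J.-P.~Serre, \emph{Local fields}, Springer, 1979.
\bibitem{SW} D.~Simmons and B.~Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019).
\bibitem{Vi} E.~B.~Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).
\end{thebibliography}
\end{document}
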